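# Non-power word maps are almost uniform on alternating groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $w\ne1$ be an element of a free group that is not a proper power. We prove that the value of $w$ at independent uniform elements of $A_N$ is within $O(N^{-c})$ of uniform in total variation. For several such words, no two conjugate up to inversion, the entire cycle types are asymptotically independent. We also show that $w(A_N)$ contains the $N$-cycles for all large odd $N$. This solves two problems of Larsen and Shalev on the images of arbitrary nontrivial words.

## 1. Introduction

A word $w$ in the free group $F_d=\langle a_1,\dots,a_d\rangle$ defines a map $G^d\to G$ for every group $G$, with image $w(G)$. It is *almost uniform* on the alternating groups if, for $\sigma$ uniform in $A_N^d$, the total variation distance from $w(\sigma)$ to a uniform element of $A_N$ tends to $0$. We determine which words have this property.

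### Previous results

Almost uniformity was known for words of special shapes:

- the commutator, by Garion and Shalev [GS];
- words in which each variable occurs once with each sign, by Larsen and Shalev [LS3];
- products of two nontrivial words in disjoint variables, by Larsen and Shalev [LS2]. Larsen, Shalev and Tiep [LST] extended this to all finite simple groups.

For a general non-power word, the known limit laws concern short cycles. Nica [Ni] proved that the number of cycles of a fixed length has the same Poisson limit as in a uniform permutation. Sharper estimates for such statistics are in [PP, HP, Ca], and independence for different words is in [PZ]. Kammoun and Maïda [KM] generalise Nica's theorem and mention long cycles as a question beyond their study. To my knowledge, even the limit law of the longest cycle was unknown for general non-power words.

Larsen and Shalev [LS1] proved that, for every $w\neq1$ and large $N$, the set $w(A_N)$ has density at least $N^{-C}$ and contains a permutation with at most $k$ cycles, for absolute constants $C$ and $k$. (The arXiv version, whose numbering we use, has $C=4+\epsilon$ and $k=23$.) They posed two problems.

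- **Problem 1.4.** What is the least possible $k$? Does $w(A_N)$ always contain a cycle of length $N-O_w(1)$?
- **Problem 1.10.** Is $|w(A_N)|\ge |A_N|/N$ for every $w\ne1$ and all large $N$?

### New results

Call $w_1,\dots,w_k\in F_d\setminus\{1\}$ *separated* if none is a proper power and $w_i$ is not conjugate to $w_{i'}^{\pm1}$ for $i\ne i'$.

**Theorem 1.** *Let $w_1,\dots,w_k$ be separated and let $\varepsilon\in\{\pm1\}^d$. Let $\sigma_1,\dots,\sigma_d\in S_N$ be independent, with $\sigma_t$ uniform among the permutations of sign $\varepsilon_t$. Let $\pi_1,\dots,\pi_k\in S_N$ be independent, with $\pi_i$ uniform among the permutations of sign $w_i(\varepsilon)$. Then*
$$d_{TV}\Big(\big(\operatorname{type}w_i(\sigma)\big)_{i\le k},\ \big(\operatorname{type}\pi_i\big)_{i\le k}\Big)\le CN^{-c},$$
*where type means cycle type and $C,c>0$ depend only on the words.*

**Theorem 2.** *If $w\ne1$ is not a proper power, then $w(A_N)$ contains all $N$-cycles for every sufficiently large odd $N$.*

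**Corollary 3.** *A word $w\neq 1$ is almost uniform on the alternating groups if and only if it is not a proper power. In that case the distance to uniform is $O(N^{-c})$, so $|w(A_N)|=(1-O(N^{-c}))|A_N|$. For $\sigma$ uniform in $S_N^d$, such a $w(\sigma)$ is within $O(N^{-c})$ of uniform on $A_N$ if all exponent sums of $w$ are even, and of uniform on $S_N$ otherwise.*

Limit laws for uniform permutations therefore transfer to every non-power word. Examples are the Poisson–Dirichlet law for the long cycles and the central limit theorems for the number of cycles and the logarithm of the order.

**Corollary 4.** *Let $w=u^e$, where $e\ge1$ and $u\ne1$ is not a proper power. For large $N$:*

1. *$|w(A_N)|\ge c_wN^{\varphi(2e)/(2e)-1}|A_N|\geq |A_N|/N$, where $\varphi$ is Euler's function.*
2. *$w(A_N)$ contains a cycle of length greater than $N-2e$.*
3. *$w(A_N)$ contains a permutation with at most three cycles. No smaller number works for all $w$.*

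This solves both problems.

### Method

Petri [Pe] proved that the short curves on a random triangulated surface are asymptotically independent of its genus. He removes a prescribed circuit by cutting and regluing. The operation respects the counting measure and preserves the cycle statistic under study, which lets him compare the laws of that statistic with and without the circuit.

We use a similar operation on the circuits that spell powers of a word in a random Schreier graph. Our surgery cuts two edges and reglues them. It creates or removes a circuit of prescribed length, possibly of order $N$, while preserving the other relevant cycle data.

Petri completes his argument with character estimates, following Gamburd [Ga]. These require a convolution of conjugacy classes, which a general word does not provide. We use entropy instead, to show that the different passages of a word through one edge lie at nearly independent places along its cycles.

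Several ingredients have precedents. Lemma 9 is the first-moment inequality behind Bowen's $f$-invariant [Bo]; see also [BS]. Proposition 10 uses the proof of Shearer's inequality [CGFS]. Switchings were combined with Stein's method in [Jo]. Sections 5 and 6 are inspired by the split–merge characterisation of the Poisson–Dirichlet law [DMZZ, Sc].

## 2. Strands and switches

Permutations act on the right of $[N]=\{1,\dots,N\}$. Constants $C,c>0$ depend only on the words and may change from line to line. We take $N$ large.

### Normalisation

Take the words cyclically reduced, and substitute $a_tb_t^2$ for $a_t$, where $b_1,\dots,b_d$ are new generators. Assign to the $b_t$ independent uniform elements of $S_N$. This does not change the joint law of the word values. The new words are cyclically reduced. They are also separated, as one sees by setting $b_t=1$.

After inverting and rotating words, which does not affect cycle types, we may assume:

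> Each $w_i$ begins with some $b_t$, and each $b_t$ occurs an even number of times, counting both signs, in every $w_i$.

Let $S$ be the set of all $2d$ generators and $S^\pm=S\cup S^{-1}$. Let $\mathbb P_0$ be the uniform measure on tuples $\sigma\in S_N^S$. Our measure $\mathbb P$ is $\mathbb P_0$ conditioned on the signs of the $\sigma_{a_t}$, so $\mathbb P\le2^d\,\mathbb P_0$. We write $xu$ for the image of $x$ under $u(\sigma)$.

### Strands

The Schreier graph has vertex set $[N]$ and an edge from $x$ to $xa$ for each $a\in S$. The half-edges at each vertex are indexed by $S^\pm$.

Let $L_i$ be the length of $w_i$. The set of *phases* is $J=\{(i,t):i\le k,\ t\in\mathbb Z/L_i\}$, with $(i,t)\pm1=(i,t\pm1)$. Write $w_i=s_{(i,0)}\cdots s_{(i,L_i-1)}$. A *strand over $x$* is a pair $(x,j)\in[N]\times J$. Define a permutation of the strands by
$$(x,j)T=(xs_j,\,j+1).$$
An $\ell$-cycle of $w_i(\sigma)$ corresponds to a cycle of $T$ with $\ell L_i$ steps. We call $\ell$ the *size* of this $T$-cycle.

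A strand of phase $j$ uses the two distinct half-edges $s_j$ and $s_{j-1}^{-1}$. Put
$$E_s=\{j\in J: s_j=s\text{ or }s_{j-1}^{-1}=s\}\qquad(s\in S^\pm).$$
Every phase belongs to exactly two of these sets.

Each phase $j$ determines two infinite reduced words, its *rays* $s_js_{j+1}\cdots$ and $s_{j-1}^{-1}s_{j-2}^{-1}\cdots$. These $2|J|$ rays are distinct. Indeed, their shortest periods are the rotations of the $w_i^{\pm1}$. These rotations are distinct because the family is separated and no nontrivial element of a free group is conjugate to its inverse. Fix $D\ge\max L_i$ such that **the rays have distinct prefixes of length $D$**.

An *arc* is a sequence of distinct consecutive strands $\omega,\omega T,\dots,\omega T^n$ with $n\geq1$. A strand in a set $Y$ is *crowded* if another strand of $Y$ lies over the same vertex.

**Lemma 5.** *Let $Y$ be a $T$-cycle or a union of at most $|J|$ disjoint arcs. Suppose the graph $\Gamma$ traced by $Y$ is connected, and put $K=|E(\Gamma)|-|V(\Gamma)|+1$. The number of crowded strands is at most $C(K-1)$ for a cycle, and at most $C(K+1)$ for a union of arcs.*

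*Proof.* Suppose two strands of $Y$ lie over $v$. Then $v$ is within distance $D$ of an end of an arc or of a vertex of $\Gamma$-degree at least $3$. Otherwise both strands leave $v$ by a common half-edge and pass through vertices of degree $2$ for $D$ steps, so two different rays share a prefix of length $D$.

Balls of radius $D$ have bounded size. Also $\sum_v(\deg_\Gamma v-2)=2(K-1)$, and only ends of arcs can have degree $1$. Both bounds follow. ∎

### Switches

Fix $b\in\{b_1,\dots,b_d\}$. For $x,y\in[N]$, obtain $\sigma^{xy}$ from $\sigma$ by replacing $\sigma_b$ with $(x\,y)\sigma_b$, where $(x\,x)$ is the identity. The map
$$(\sigma,x,y)\longmapsto(\sigma^{xy},x,y)\tag{1}$$
is an involution, and it preserves both $\mathbb P(\sigma)$ and $\mathbb P_0(\sigma)$.

The *marks* are the strands $(x,j)$ and $(y,j)$ with $j\in E_b$. Let $\tau$ exchange the two marks of each such phase. Write $\tau=\tau_+\tau_-$, where $\tau_+$ acts on the phases with $s_j=b$ and $\tau_-$ on those with $s_{j-1}=b^{-1}$. The new strand permutation is
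$$\tau_+T\tau_-=\tau_-(\tau T)\tau_-.$$
So, up to renaming marks within their phases, it is $\tau T$.

A *gap* consists of the strands after one mark, up to and including the next mark on its cycle. Passing from $T$ to $\tau T$ keeps all gaps and all unmarked cycles. It exchanges the two gaps that follow the marks of each phase.

## 3. Short cycles

Let $Z_{i,\ell}$ be the number of $\ell$-cycles of $w_i(\sigma)$.

Under $\mathbb P_0$, follow prescribed words of total length $n\le N/2$ from a vertex, revealing edges as they are needed. A step along an unrevealed edge is *fresh*. Its endpoint is conditionally uniform on at least $N-n$ vertices. The number $K$ of the traced graph counts the fresh steps that end at a previously visited vertex. Hence
$$K\text{ is stochastically dominated by }\operatorname{Bin}(n,2n/N).\tag{2}$$

**Lemma 6.** *For $\ell\le cN$ we have $\mathbb E_0[\ell Z_{i,\ell}]\le1+C\ell/N$.*

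*Proof.* Put $n=\ell L_i$. Call a point $x$ on an $\ell$-cycle of $w_i(\sigma)$ *lonely* if $(x,(i,0))$ is not crowded in its own $T$-cycle. The walk $w_i^\ell$ from such an $x$ visits $x$ only at its two ends, so its last step is fresh. Conditioning on the first $n-1$ steps gives
$$\mathbb P_0(x\text{ lonely})\le\frac1{N-n},\qquad \mathbb E_0[K-1;\ x\text{ lonely}]\le\frac{2n^2/N}{N-n}.$$
The expected number of lonely points is therefore at most $1+C\ell/N$.

Next consider the cycles on which at least half the points are lonely. By Lemma 5, their other points number at most
$$\frac{C}{\ell}\sum_{x\text{ lonely}}(K_x-1),$$
where $K_x$ refers to the cycle of $x$. This has expectation $O(\ell/N)$.

On each remaining cycle, Lemma 5 gives $K\ge t:=1+\lceil c'\ell\rceil\ge2$ for a constant $c'>0$. By (2), the expected number of points on such cycles is at most
$$N\binom nt(2n/N)^t\le N(C\ell/N)^t\le N(C\ell/N)^2\,2^{2-t}=O(1/N),$$
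provided $\ell/N$ is small enough. ∎

It follows, under either measure and for all $n\geq1$, that
$$\mathbb E\sum_{\ell\le n}\ell Z_{i,\ell}\le Cn,\qquad \mathbb E\sum_\ell Z_{i,\ell}\le C\log N.\tag{3}$$

Call $x$ *$n$-recurrent* if $(x,j)T^t$ lies over $x$ for some $j\in J$ and $1\le t\le n$.

**Lemma 7.** *For uniform $x$, we have $\mathbb P_0(x\text{ is }n\text{-recurrent})\le Cn/N$.*

*Proof.* We may assume $n\le cN$. Fix a phase $j$ of $w_i$. By (3), the strands $(x,j)T^t$ with $0\le t\le nL_i+n$ form an arc, except with probability $O(n/N)$. This arc has at most $CK$ crowded strands: use Lemma 5 if $K\ge1$, and note that a non-backtracking walk in a tree has none.

Given $\sigma$, each of the $n$ strands $(x,j)T^{tL_i}$ with $0\le t<n$ is uniform among the strands of phase $j$. If one of them returns over its own vertex within $n$ steps, it is crowded. The probability of such a return is thus at most $O(n/N)+C\,\mathbb E_0K/n=O(n/N)$. Sum over $j$. ∎

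**Proposition 8.** *Under $\mathbb P$, the vector $(Z_{i,\ell})_{i\le k,\,\ell\le B}$ is within $CB/N$ in total variation of independent Poisson variables with means $1/\ell$.*

*Proof.* We may assume $B\le cN$. Fix $i$, put $o=(i,0)$, and switch at the first letter $b$ of $w_i$. Write $Z_{\le\ell}=(Z_{i',\ell'})_{i'\le k,\,\ell'\le\ell}$, and let $\mathbf e$ be the unit vector in coordinate $(i,\ell)$.

Put $y=xw_i^\ell$. Call $(\sigma,x)$ *$\ell$-good* if $y$ lies on an $\ell$-cycle of $w_i(\sigma^{xy})$ and
$$Z_{\le\ell}(\sigma^{xy})=Z_{\le\ell}(\sigma)+\mathbf e.$$
Let $\beta_\ell$ be the $\mathbb P_0$-probability of failure for uniform $x$. We claim that
$$\sum_{\ell\le n}\beta_\ell\le Cn^2/N\qquad(n\le cN).\tag{4}$$

*The case $\ell<D$.* By (2), with probability $1-O(1/N)$ the ball of radius $3D^2$ about $x$ induces a tree. After the switch, the same vertices induce a graph with exactly one circuit, which reads $w_i^\ell$ from $y$. Every cycle of size at most $\ell$ through a switched edge, old or new, stays on these vertices. There is no such cycle before the switch. Afterwards there is exactly one, because the rays are distinct. So $\beta_\ell=O(1/N)$.

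*The case $D\le\ell\le n$.* Let $Y=\{(x,j)T^t:j\in J,\ |t|\le nD\}$. Suppose that

- $x$ is not $2nD$-recurrent, so that $Y$ consists of $|J|$ disjoint arcs;
- $y$ is not $nD$-recurrent;
- $(y,o)$ is not crowded in $Y$.

Then the only gap with at most $nD$ steps runs from $(x,o)$ to $(y,o)$. The switch closes it into a cycle of size $\ell$ through $(y,o)$. Every other marked cycle, before or after the switch, contains another gap and so has size greater than $n$. Thus $(\sigma,x)$ is $\ell$-good.

Both $x$ and $y$ are uniform given $\sigma$, so by Lemma 7 the first two conditions fail with probability $O(n/N)$ for each $\ell$. When the first holds, the third fails for at most $CK$ values of $\ell$, where $K$ refers to $Y$. For $K\geq1$ this is Lemma 5. For $K=0$ it holds because, in a tree, the rays from $x$ have separated after $D$ steps. Since $\mathbb E_0K=O(n^2/N)$, we obtain (4).

Now give each triple $(\sigma,x,y)$ mass $\mathbb P_0(\sigma)/N$. The good triples $(\sigma,x,xw_i^\ell)$ have total mass $1-\beta_\ell$. The involution (1) carries them into the set of triples for which $y$ lies on an $\ell$-cycle of $w_i$. That set has mass $\mathbb E_0[\ell Z_{i,\ell}]$. By Lemma 6, the part of it that is missed has mass at most $\beta_\ell+C\ell/N$.

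Under $\mathbb P$, the two exceptional masses grow by a factor of at most $2^d$. Hence, whenever $|\phi|\le1$,
$$\Big|\mathbb E\big[\ell^{-1}\phi(Z_{\le\ell}+\mathbf e)-Z_{i,\ell}\,\phi(Z_{\le\ell})\big]\Big|\le C\Big(\frac{\beta_\ell}\ell+\frac1N\Big).\tag{5}$$

We use the Stein–Chen lemma [BHJ, Lemma 1.1.1]. For $\lambda>0$ and $A\subseteq\mathbb Z_{\ge0}$ there is a function $g_A$ with $|g_A|\le1$ and
$$\lambda g_A(z+1)-zg_A(z)=\mathbf 1_A(z)-\operatorname{Poi}_\lambda(A).$$
Order the variables by $\ell$ and then by $i$, and let $U$ be the vector of those preceding $Z_{i,\ell}$. In (5) take $\phi=g_{A(U)}(Z_{i,\ell})$, with $\lambda=1/\ell$ and arbitrary sets $A(U)$. This shows that the law of $(U,Z_{i,\ell})$ is within $C(\beta_\ell/\ell+1/N)$ of $\operatorname{law}(U)\otimes\operatorname{Poi}_{1/\ell}$.

Sum these errors. Applying (4) on dyadic ranges gives $\sum_{\ell\le B}\beta_\ell/\ell\le CB/N$, which completes the proof. ∎

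## 4. The strands over a vertex are nearly independent

In this section, entropy $H$ and mutual information $I$ refer to a uniform $x\in[N]$, with $\sigma$ fixed.

**Lemma 9.** *With $\mathbb P_0$-probability at least $1-e^{-\sqrt N/2}$, every map $X$ from $[N]$ to a set of at most $N^{1/5}$ elements satisfies*
$$\sum_{a\in S}I\big(X(x);X(xa)\big)\le H(X(x))+N^{-1/2}.\tag{6}$$

*Proof.* Fix the target set, and prescribe the numbers
$$n_\alpha=\#\{x:X(x)=\alpha\},\qquad n^a_{\alpha\beta}=\#\{x:X(x)=\alpha,\ X(xa)=\beta\}.$$
There are $\exp(O(N^{2/5}\log N))$ choices. Each determines the entropy $H$ and the informations $I_a$ in (6). At most $e^{NH}$ maps $X$ have the given $n_\alpha$. For each of them, $\sigma_a$ produces the given $n^a_{\alpha\beta}$ with probability
$$\frac{\prod_\alpha(n_\alpha!)^2}{N!\prod_{\alpha,\beta}n^a_{\alpha\beta}!}=\exp\big(-NI_a+O(N^{2/5}\log N)\big),$$
by Stirling's formula. Multiply over $a$ and take a union bound over the choices that violate (6). ∎

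Call $\sigma$ *regular* if it satisfies the conclusion of Lemma 9 and $T$ has at most $\sqrt N$ cycles.

For each $i$, number the points from $1$ to $N$ by listing the cycles of $w_i(\sigma)$ one after another, each in its cyclic order. Give the number of $x$ to each strand $(x,(i,0))T^t$ with $0\le t<L_i$. Write $P_j(x)$ for the number of $(x,j)$, and call it the *position* of that strand. Each $P_j$ is a bijection of $[N]$.

**Proposition 10.** *Let $\sigma$ be regular. For all intervals $I_j\subseteq[N]$, all $j_0\in J$ and all $\theta\in\mathbb R$,*
$$\Big|\frac1N\sum_x e^{2\pi\mathrm i\theta P_{j_0}(x)}\prod_{j\in J}\mathbf 1_{I_j}(P_j(x))-\frac1N\sum_{t\in I_{j_0}}e^{2\pi\mathrm i\theta t}\prod_{j\ne j_0}\frac{|I_j|}N\Big|\le CN^{-c}.$$

*Proof.* Put $M=\lfloor N^{1/(20|J|)}\rfloor$ and $\eta=(\log M)/M$. Give a strand in position $t$ the colour
$$\Big(t\bmod M,\ \ \big\lfloor M\{\theta M\lfloor t/M\rfloor\}\big\rfloor,\ \ (\mathbf 1_{I_j}(t))_{j\in J}\Big),$$
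where braces denote the fractional part. There are at most $2^{|J|}M^2$ colours, and the colour determines $e^{2\pi\mathrm i\theta t}$ up to $O(1/M)$.

Let $X_j(x)$ be the colour of $(x,j)$. Put $X_U=(X_j)_{j\in U}$ and $X=X_J$. Then (6) applies to $X$.

*Step 1: colours propagate.* The colour of $(x,j)T$ equals that of $(x,j)$ unless $j$ is the last phase of a word. In that case it is obtained by adding $1$ to the first coordinate, except at the ends of cycles, of the intervals $I_j$, and of blocks of $M$ positions. The exceptions form a fraction $O(1/M)$ of the points. By Fano's inequality, each of two consecutive colours has conditional entropy $O(\eta)$ given the other.

For $j\in E_s$, put $j^s=j+1$ if $s_j=s$, and $j^s=j-1$ otherwise. This is a bijection $E_s\to E_{s^{-1}}$, and the strands $(x,j)$ and $(xs,j^s)$ are consecutive. So for $U\subseteq E_s$,
$$H\big(X_U(x)\mid X_{U^s}(xs)\big)+H\big(X_{U^s}(xs)\mid X_U(x)\big)=O(\eta).\tag{7}$$
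In particular $I(X(x);X(xs))\ge H(X_{E_s})-O(\eta)$. This information is the same for $s$ and $s^{-1}$, so (6) gives
$$\sum_{s\in S^\pm}H(X_{E_s})\le2H(X)+O(\eta).\tag{8}$$

*Step 2: strands using different half-edges.* Fix $s$ and order $J$ so that $E_s$ comes last. Let $h_j$ be the entropy of $X_j$ given all earlier variables, so that $\sum_j h_j=H(X)$. For every $s'$ we have $H(X_{E_{s'}})\ge\sum_{j\in E_{s'}}h_j$. For $s'=s$, the difference between the two sides is $I(X_{E_s};X_{J\setminus E_s})$. Each phase lies in exactly two sets $E_{s'}$, so summing over $s'$ and using (8) gives
$$I(X_{E_s};X_{J\setminus E_s})=O(\eta).\tag{9}$$

*Step 3: full independence.* Put $\Lambda(U)=\sum_{j\in U}H(X_j)-H(X_U)$. We prove $\Lambda(U)=O(\eta)$ by induction on $|U|$. This is trivial for $|U|\le1$. If some $E_s$ splits $U$ into two nonempty parts, then (9) gives
$$\Lambda(U)\le\Lambda(U\cap E_s)+\Lambda(U\setminus E_s)+O(\eta),$$
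and the induction hypothesis applies.

Otherwise all phases in $U$ use the same two half-edges. Choose one of them, $s$, and replace $U$ by $U^s$. By (7), this changes $\Lambda$ by $O(\eta)$. If $U^s$ is still not split, its phases all use $s^{-1}$ and one other common half-edge. Cross that one, and continue. Distinct rays have distinct prefixes of length $D$, so we reach a split set within $D$ steps. This completes the induction.

By Pinsker's inequality, the law of $X$ is within $O(\sqrt\eta)$ of the product of its marginals. Each $P_j(x)$ is uniform, so the proposition follows. ∎

Fix $E\subseteq J$ and $j_0\in E$, and write $P(x)=(P_j(x))_{j\in E}$. Call $R\subseteq[N]^E\times[N]^E$ *simple* if membership depends only on the relative order, including ties, of the $2|E|$ coordinates and at most $2k+4$ fixed thresholds in $[N]$.

**Lemma 11.** *Let $\sigma$ be regular, $R$ simple and $\psi:\mathbb Z\to[-1,1]$ arbitrary. Let $x,y\in[N]$ and $u,v\in[N]^E$ be independent and uniform. Then*
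$$\Big|\mathbb E_{x,y}\big[\mathbf 1_R(P(x),P(y))\,\psi(P_{j_0}(y)-P_{j_0}(x))\big]-\mathbb E_{u,v}\big[\mathbf 1_R(u,v)\,\psi(v_{j_0}-u_{j_0})\big]\Big|\le CN^{-c}.$$

*Proof.* First replace $R$ by a box $Q\times Q'$, where $Q=\prod_j I_j$ and $Q'$ are products of intervals. Put
$$F(t)=\#\{x:P(x)\in Q,\ P_{j_0}(x)=t\},\qquad F_0(t)=\mathbf 1_{I_{j_0}}(t)\prod_{j\ne j_0}|I_j|/N,$$
and define $F',F_0'$ from $Q'$ in the same way. All four functions take values in $[0,1]$. Proposition 10 bounds the Fourier transforms of $F-F_0$ and $F'-F_0'$ uniformly by $CN^{1-c}$.

We may take $\psi$ supported on $(-N,N)$. Parseval's identity and the Cauchy–Schwarz inequality then give
$$\Big|\sum_{t,t'}\big(F(t)F'(t')-F_0(t)F_0'(t')\big)\psi(t'-t)\Big|\le 2CN^{1-c}\sqrt N\sqrt{2N}.$$
Dividing by $N^2$ proves the estimate for boxes.

Now cut $[N]$ into $O(M)$ intervals of length at most $2N/M$, with each threshold an interval by itself. This gives $O(M^{2|E|})$ boxes. A box whose sides are all distinct lies inside $R$ or is disjoint from it. The remaining boxes have total uniform measure $O(1/M)$, and the box estimate with $\psi=1$ controls their measure under $(P(x),P(y))$. The total error is $O(1/M+M^{2|E|}N^{-c})$. Take $M$ to be a small power of $N$. ∎

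## 5. Long cycles

For a partition $\lambda$ with $m_\ell$ parts equal to $\ell$, put $z_\lambda=\prod_\ell\ell^{m_\ell}m_\ell!$. Thus $1/z_\lambda$ is the proportion of permutations of type $\lambda$. Write $(\rho,p,\dots)$ for the partition $\rho$ with parts $p,\dots$ added.

If $\lambda=(\rho,p_1,\dots,p_t)$, then $z_\lambda/z_\rho$ counts the ways to choose $t$ points, in order, on distinct cycles of lengths $p_1,\dots,p_t$ of a permutation of type $\lambda$. In particular,
$$\sum_{\rho,\,p:\ (\rho,p)=\lambda}\frac1{z_\rho}=\frac{|\lambda|}{z_\lambda}.\tag{10}$$

We concentrate on $w_1$. Let $\nu$ denote a list of cycle types for $w_2,\dots,w_k$, and define
$$f_\nu(\lambda)=z_\lambda\,\mathbb P\big(\operatorname{type}w_1(\sigma)=\lambda,\ (\operatorname{type}w_i(\sigma))_{i\ge2}=\nu\big).$$

### Four patterns

Switch at the first letter $b$ of $w_1$, and put $E=E_b$. Name the phases of $w_1$ that lie in $E$ as $1,\dots,m$. Here $m\ge2$ is even. Let $\Xi$ be the string
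$$3\,4\,3\,4\ \ 5\,6\,5\,6\ \cdots\ (m-1)\,m\,(m-1)\,m,$$
which is empty if $m=2$.

Each block of $\Xi$ is neutral under a switch. If four consecutive marks occur in the order $3,4,3',4'$ under $T$, they occur in the order $3,4',3',4$ under $\tau T$, and are followed by the same gap as before.

For each $i\ge2$, pair up the phases of $w_i$ that lie in $E$ and form a string $\Xi_i$ of such blocks. In every pattern below we require that the marks of $w_i$, if there are any, lie on one cycle, with phases in cyclic order $\Xi_i$. A switch preserves this requirement and the type of $w_i(\sigma)$.

For the marks of $w_1$ we consider four patterns. Each bracket lists the phases of the marks on one cycle, in cyclic order. All marks must be distinct.

| Pattern | Marked cycles | Type of $w_1(\sigma)$ |
|---|---|---|
| $\Pi_1$ | $(1\,1\,2\,\Xi)\,(2)$ | $\lambda^1=(\rho,p+q,r)$ |
| $\Pi_2$ | $(1)\,(1\,2\,2\,\Xi)$ | $\lambda^2=(\rho,p,q+r)$ |
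| $\Pi_3$ | $(1)\,(1\,2\,\Xi)\,(2)$ | $\lambda^3=(\rho,p,q,r)$ |
| $\Pi_4$ | $(1\,1\,2\,2\,\Xi)$ | $\lambda^4=(\rho,p+q+r)$ |

In each pattern exactly one gap runs from phase $1$ to phase $1$, and it has $pL_1$ steps. Exactly one runs from phase $2$ to phase $2$, and it has $rL_1$ steps. The other gaps of $w_1$ have $qL_1$ steps in total. The partition $\rho$ records the unmarked cycles.

Exchanging the gaps that follow equal phases shows that the switch interchanges $\Pi_1$ with $\Pi_2$, and $\Pi_3$ with $\Pi_4$. It preserves the data $(\nu,\rho,p,q,r)$. Let $\Phi_t(\nu,\rho,p,q,r)$ be the probability of pattern $\Pi_t$ with these data, for $\sigma\sim\mathbb P$ and independent uniform $x,y$. Since (1) preserves the measure,
$$\Phi_1=\Phi_2,\qquad\Phi_3=\Phi_4.\tag{11}$$

### Comparison with independent marks

Define $\Phi^0_t$ in the same way, but with the marks replaced by independent uniform strands of the same phases. In this model, let $h(\nu)\le1$ be the probability, given $\nu$, of the requirement on $w_2,\dots,w_k$. Let $N^{-1/2}\le\delta\le1$. Placing the marks of each word on its largest cycle shows that
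$$h(\nu)\ge c\,\delta^{2|J|}\quad\text{if every partition in $\nu$ has a part greater than }\delta N.\tag{12}$$

Let $W(q)$ be $2^m$ times the number of ways to place marks with phases $2,\Xi$, in that order, between two strands of phase $1$ that are $qL_1$ steps apart. There are $2m-3$ marks to place, so
$$\binom q{2m-3}\le W(q)\le2^mq^{2m-3}.\tag{13}$$
We claim that
$$\Phi^0_t=N^{-2m}\,h(\nu)\,W(q)\,f_\nu(\lambda^t)/z_\rho.\tag{14}$$
Indeed, the types have probability $f_\nu(\lambda^t)/z_{\lambda^t}$. There are $z_{\lambda^t}/z_\rho$ ways to place the first mark of each bracket. After the two gaps of prescribed lengths are contracted, the remaining placements are those counted in $W(q)$. The factor $2^m$ accounts for the order of the two marks of each phase.

Next we show that
$$\sum_{\nu,\rho,p,q,r}|\Phi_t-\Phi_t^0|\le CN^{-c}\quad(t=1,2,3),\qquad \sum_{\nu,\rho,p}\Big|\sum_{q,r}(\Phi_4-\Phi_4^0)\Big|\le CN^{-c}.\tag{15}$$

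Fix a regular $\sigma$, and fix the cycles that carry the marks, of which there are at most $k+2$. For $\Pi_3$ this determines all the data. For $\Pi_1$ and $\Pi_4$, the data retained in (15) are then determined by $p$. For $\Pi_2$ they are determined by $r$.

In the last three cases, also fix which of the two marks begins the gap in question. Its size is then a function of the difference of their positions. In every case the pattern is a simple set of positions, with the ends of the chosen cycles as thresholds. Taking the supremum over $\psi$ in Lemma 11 bounds the $\ell^1$ error for this choice of cycles by $CN^{-c_0}$, for some $c_0>0$.

If $T$ has at most $N^{c_0/(2k+4)}$ cycles, there are $O(N^{c_0/2})$ choices. By (3) and Lemma 9, this bound and regularity both hold outside an event of probability $O(N^{-c})$. This proves (15).

### Approximate invariance

Put
$$\Delta_1=f_\nu(\rho,p+q,r)-f_\nu(\rho,p,q+r),\qquad\Delta_2=f_\nu(\rho,p,q,r)-f_\nu(\rho,p+q+r),$$
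and
$$\|\Delta\|=N^{-3}\sum_{\nu,\rho,p,q,r}\frac{h(\nu)}{z_\rho}\,|\Delta|.$$
The sum is over $p,q,r\ge1$ with $|\rho|+p+q+r=N$.

**Proposition 12.** *We have $\|\Delta_1\|\le CN^{-c}$. For $N^{-1/2}\le\delta\le1$ we have $\|\Delta_2\mathbf 1_{q+r>\delta N}\|\le C\delta^{-2m}N^{-c}$.*

*Proof.* By (11), (14) and (15), there is $c_1\in(0,1)$ such that
$$N^{-2m}\sum_{\nu,\rho,p,q,r}\frac{h(\nu)}{z_\rho}W(q)|\Delta_1|\le CN^{-c_1},\tag{16}$$
$$N^{-2m}\sum_{\nu,\rho,p}\frac{h(\nu)}{z_\rho}\Big|\sum_{q,r}W(q)\Delta_2\Big|\le CN^{-c_1}.\tag{17}$$

Let $q_0=N^{1-c_1/(2m)}$. By (13) and (16), the terms with $q>q_0$ contribute $O(N^{-3c_1/(2m)})$ to $\|\Delta_1\|$. The other terms contribute at most $2q_0/N$. This is because
$$N^{-2}\sum_{\nu,\rho,\alpha,\beta}f_\nu(\rho,\alpha,\beta)/z_\rho\le1,$$
the left side being the probability that two uniform points lie on different cycles of $w_1(\sigma)$. This proves the first bound. Equivalently, with $n=N-|\rho|$,
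$$N^{-3}\sum_{\nu,\rho}\frac{h(\nu)}{z_\rho}\sum_{0<q,q'<n}\big|f_\nu(\rho,q,n-q)-f_\nu(\rho,q',n-q')\big|=2\|\Delta_1\|\le CN^{-c}.\tag{18}$$

For the second bound, fix $\nu,\rho,p$ with $n:=N-|\rho|-p>\delta N$, and regard $\Delta_2$ as a function of $q$ alone. By (13), $\sum_{q'<n}W(q')\ge c(\delta N)^{2m-2}$. Comparing $\Delta_2(q)$ with its $W$-weighted mean gives
$$|\Delta_2(q)|\le C\delta^{-2m}\Big(\frac1N\sum_{q'}|\Delta_2(q)-\Delta_2(q')|+N^{2-2m}\Big|\sum_{q'}W(q')\Delta_2(q')\Big|\Big).$$
Insert this into the norm. The second term is controlled by (17). For the first, note that
$$\Delta_2(q)-\Delta_2(q')=f_\nu(\rho',q,n-q)-f_\nu(\rho',q',n-q'),\qquad\rho'=(\rho,p).$$
By (10), the pairs $\rho,p$ that give one $\rho'$ have total weight $\sum 1/z_\rho\le N/z_{\rho'}$. So the first term is controlled by (18). ∎

## 6. Proof of Theorem 1

Let $\delta=N^{-\gamma}$, where $\gamma\in(0,1/2)$ will be chosen small. Call a part *long* if it exceeds $\delta N$. Let $\kappa(\lambda)$ be the partition formed by the other parts of $\lambda$.

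Let $\mathcal P$ be the set of cycle types in $S_N$ of sign $w_1(\varepsilon)$. For $\lambda\in\mathcal P$, the partition $\kappa=\kappa(\lambda)$ determines whether the number of long parts is zero, odd, or positive and even. With $n=N-|\kappa|$, define $g_\nu(\kappa)$ in these three cases to be, respectively,
$$f_\nu(\kappa),\qquad f_\nu(\kappa,n),\qquad\frac1{n-1}\sum_{0<q<n}f_\nu(\kappa,q,n-q).$$
We claim that
$$\sum_\nu h(\nu)\sum_{\lambda\in\mathcal P}\frac{|f_\nu(\lambda)-g_\nu(\kappa(\lambda))|}{z_\lambda}\le C\delta^{-C}N^{-c}.\tag{19}$$

Starting from $\lambda$, repeatedly merge the three largest parts as long as there are at least three long parts. This defines a path in $\mathcal P$ along which $\kappa$ is constant.

We bound the total weight of the paths through a given $\lambda'$ that has a long part. Write $\lambda'=(\lambda'',n')$, with $n'$ its largest part. Every starting point has the form $\lambda''\cup\beta$, where $\beta$ is a partition of $n'$ into long parts. Let $\beta^\circ$ range over all partitions with parts in $(\delta N,N]$. By (10),
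$$n'\sum_\beta\frac1{z_\beta}\le\sum_{\beta^\circ}\frac1{z_{\beta^\circ}}=\exp\Big(\sum_{\delta N<\ell\le N}\frac1\ell\Big)\le\frac C\delta.$$
Also $z_{\lambda''\cup\beta}\ge z_{\lambda''}z_\beta$ and $z_{\lambda'}\le Nz_{\lambda''}$. Therefore
$$\sum_{\lambda\text{ whose path contains }\lambda'}\frac1{z_\lambda}\le\frac{C\delta^{-2}}{z_{\lambda'}}.\tag{20}$$

Apply the triangle inequality along each path, and then (20). A merging step from $\lambda'=(\rho,p,q,r)$ costs $|\Delta_2|$, and $z_{\lambda'}\ge z_\rho(\delta N)^3$. These steps contribute at most $C\delta^{-5}\|\Delta_2\mathbf 1_{q+r>\delta N}\|$ to (19).

At the end of a path, $f_\nu=g_\nu$ unless two long parts remain. In that case $z_{\lambda'}\ge z_\kappa(\delta N)^2$ and $n-1\ge\delta N$. By (18), the endpoints contribute at most $C\delta^{-5}\|\Delta_1\|$. Proposition 12 now gives (19).

Let $\mu$ be the joint law of the types of the $w_i(\sigma)$, let $\mu_*$ be that of the $\pi_i$, and put $F=d\mu/d\mu_*$. The measure $\mu_*$ is a product, and its first factor gives mass $2/z_\lambda$ to each $\lambda\in\mathcal P$. Let $\mathsf E_i$ denote conditional expectation under $\mu_*$ given $\kappa(\lambda_i)$ and all $\lambda_{i'}$ with $i'\ne i$.

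By (3) and Markov's inequality, the $\mu$-probability that some partition in $\nu$ has no long part is $O(\delta)$. For those $\nu$, approximate $F$ by $0$. For the other $\nu$, use (12) and (19). It follows that $F$ is within $C(\delta+\delta^{-C}N^{-c})$ in $L^1(\mu_*)$ of a function of $(\kappa(\lambda_1),\nu)$. Since $\mathsf E_1$ is a contraction that fixes such functions,
$$\|F-\mathsf E_1F\|_{L^1(\mu_*)}\le C(\delta+\delta^{-C}N^{-c}).$$
The same argument applies to each $\mathsf E_i$. Telescoping gives the same bound for $\|F-\mathsf E_1\cdots\mathsf E_kF\|_{L^1(\mu_*)}$.

Because $\mu_*$ is a product, $\|\mathsf E_1\cdots\mathsf E_kF-1\|_{L^1(\mu_*)}$ is twice the total variation distance between the laws of $(\kappa(\lambda_i))_{i\le k}$ under $\mu$ and under $\mu_*$. Proposition 8 applies to both laws, since $\mu_*$ arises from the separated family of $k$ distinct generators. So this distance is $O(\delta)$. Altogether,
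$$d_{TV}(\mu,\mu_*)\le C(\delta+\delta^{-C}N^{-c}),$$
with constants independent of $\gamma$. Choosing $\gamma$ small proves Theorem 1. ∎

## 7. Images of word maps

**Proof of Theorem 2.** Take $k=1$ and all signs $+1$, and keep the notation $b,m$ of Section 5. Each fixed sequence of switches preserves $\mathbb P$. By Lemma 9, a union bound and (3), we can choose $\sigma$ in the support of $\mathbb P$ such that

- $T$ has $O(\log N)$ cycles;
- every tuple obtained from $\sigma$ by at most $N^{1/4}$ switches satisfies the conclusion of Lemma 9.

We will make $O(\log N)$ switches. Each changes the number of cycles by at most $m$. So all the tuples we meet are regular and have $O(\log N)$ cycles. Call a cycle *large* if its size is at least $N/\log^2N$.

Suppose some cycle is not large. Choose $x$ with a mark on it. The largest cycle has size at least $cN/\log N$. Divide its positions into $6m$ nearly equal intervals, grouped into $2m$ consecutive triples. At least $m$ triples contain no mark over $x$. By Proposition 10 with $\theta=0$, there is a $y$ whose $m$ marks lie in the middle intervals of $m$ different such triples.

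Every gap that begins or ends at a mark over $y$ now has at least $cN/\log N$ steps. After the switch, every marked cycle contains such a gap, and so is large. Thus the number of cycles that are not large has decreased. Repeat until all cycles are large.

If at least three cycles remain, choose three of them. Independent marks form the pattern $\Pi_3$ on them with probability at least $(\log N)^{-C}$. By Lemma 11, some pair $x,y$ forms this pattern, and its switch merges the three cycles. Repeat until at most two cycles remain.

The word value is even and $N$ is odd, so exactly one cycle remains. The permutations $\sigma_{a_t}\sigma_{b_t}^2$ are all even, so the original word takes an $N$-cycle as a value on $A_N$. Finally, $w(A_N)$ is invariant under conjugation by $S_N$. ∎

**Proof of Corollary 3.** All the laws involved are invariant under conjugation by $S_N$, so their distances equal the distances between the laws of the cycle types. For a non-power word, apply Theorem 1 with $k=1$. In the case of $S_N$, average over $\varepsilon$.

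Now let $w=u^e$ with $e\ge2$, and let $p$ be a prime dividing $e$. In a $p$-th power, the number of $p$-cycles is divisible by $p$. A uniform element of $A_N$ has exactly one $p$-cycle with probability tending to $p^{-1}\exp(-1/p)>0$, by Proposition 8. So $w$ is not almost uniform. ∎

**Proof of Corollary 4.** Let $\mathcal A$ be the set of integers $n\ge N_0$ coprime to $2e$, where $N_0$ comes from Theorem 2 for $u$. For $n\in\mathcal A$, every $n$-cycle is the $e$-th power of an $n$-cycle, and hence lies in $w(A_n)$. Taking disjoint unions of actions, we see that $w(A_N)$ contains every permutation whose nontrivial cycles all have lengths in $\mathcal A$.

For part 2, take $n\in(N-2e,N]$ with $n\equiv1\pmod{2e}$.

By the Chinese remainder theorem, each even $n\in[N/2,N]$ has at least $cN$ representations as a sum of two elements of $\mathcal A$ exceeding $N/10$. Each odd $n$ in this range has at least $cN^2$ representations as a sum of three such elements.

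Taking $n=N$ gives the upper bound in part 3. For sharpness, let $w=a_1^3$ and let $N$ be an odd multiple of $3$. An $N$-cycle is then not a cube, and a permutation with exactly two cycles is odd.

For part 1, put $\alpha=\varphi(2e)/(2e)$. Let $\rho$ range over all partitions with parts in $\mathcal A\cap[1,N/10]$. Then
$$\sum_\rho\frac1{z_\rho}=\exp\Big(\sum_{\ell\in\mathcal A,\ \ell\le N/10}\frac1\ell\Big)\ge cN^\alpha.$$
Under the normalised weights, the multiplicity of $\ell$ is Poisson with mean $1/\ell$, so $|\rho|$ has mean at most $N/10$. Hence the partitions with $|\rho|\le N/2$ carry at least $4/5$ of the weight.

Complete each such $\rho$ to a partition of $N$ by two or three parts as above. The completions have total weight at least $c/(Nz_\rho)$, and different $\rho$ have different completions. All of them are types of elements of $w(A_N)$. Therefore $|w(A_N)|\ge cN^{\alpha-1}N!$. ∎
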